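\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\MV}{MV}
\DeclareMathOperator{\rmax}{rmax}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem*{Th*}{Theorem}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}

\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Ex}[Th]{Example}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{DEFIN}{Definition}

\begin{document}

\title[Integrable systems without finite generation]{Integrable systems and Okounkov bodies\\ without finite generation}
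\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Delta$ be the Newton--Okounkov body of a polarized projective manifold $X$ with respect to a valuation with one-dimensional leaves. When the value semigroup is finitely generated, Harada and Kaveh constructed a continuous integrable system on $X$ with image $\Delta$ which generates a torus action on a dense open set. We determine how far finite generation can be removed. In the first part we prove their statement for every such valuation, and also for transcendental K\"ahler classes, with a torus action that has finite kernel. The action can be made free if $\Delta$ is replaced by any convex body in its interior, or if continuity is given up. In the second part we show that one of these concessions is necessary. On a del Pezzo surface of degree four we find a pentagonal Newton--Okounkov body that is not the image of any continuous integrable system generating a free torus action over its interior. The constructions use pluripotential theory in place of toric degenerations, and the obstruction comes from pseudoholomorphic curves.
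\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The simplest completely integrable systems are the moment maps of toric manifolds. They have action-angle coordinates on a dense open set, and their images are convex. Harada and Kaveh \cite{HK} discovered that many projective varieties without any symmetry carry systems of the same kind, provided that the action variables are only required to be continuous outside that open set. The images of their systems are Newton--Okounkov bodies. Their construction needs a certain semigroup to be finitely generated, a condition which is hard to check and often false. The purpose of this paper is to remove this condition as far as it can be removed.

We first give a name to the systems in question. Let $T^n=\R^n/\Z^n$, and equip $\R^n\times T^n$ with the form $\sum dy_i\wedge d\theta_i$. A convex body is a compact convex set $K$ with nonempty interior $K^\circ$.

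\begin{DEFIN}\label{def-toric}
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$ and $K\subset\R^n$ a convex body. A \textbf{toric system with image $K$} is a continuous map $\mu:M\to K$ such that:
\begin{itemize}
\item[(a)] there is a symplectomorphism $\iota:K^\circ\times T^n\to U:=\mu^{-1}(K^\circ)$ with $\mu(\iota(y,\theta))=y$;
\item[(b)] $U$ is dense in $M$.
\end{itemize}
\end{DEFIN}

The components of a toric system form an integrable system in the sense of \cite{HK}: they are continuous on $M$, and on a dense open set they are smooth, independent and in involution. They generate a free Hamiltonian action of $T^n$ on $U$, and $\mu$ is onto by compactness.

We work in two settings. In both, $X$ is connected of complex dimension $n\geq1$, and $\vol\Delta=\int_X\omega^n/n!$.
\begin{itemize}
\item[(I)] $X$ is a smooth projective variety, $L$ is an ample line bundle, $\omega\in c_1(L)$ is a K\"ahler form, and $v:\C(X)^*\to\Z^n$ is a surjective valuation with one-dimensional leaves. Here $\Delta$ is the Newton--Okounkov body of $(X,L,v)$ \cite{KK,LM}.
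\item[(II)] $(X,\omega)$ is a compact K\"ahler manifold. We are given a complete flag of submanifolds $Y_1\supset\dots\supset Y_n$, either of $X$, or of the blow-up of $X$ at a point with $Y_1$ the exceptional divisor. Here $\Delta$ is the transcendental Okounkov body of $[\omega]$ \cite{DRWXZ}.
\end{itemize}

Theorem B of \cite{HK} concerns setting (I) with $L$ very ample. It states that if the value semigroup is finitely generated, then there is an integrable system with image $\Delta$ which generates a torus action on a dense open set containing the preimage of $\Delta^\circ$. The system constructed there is toric in the sense of Definition~\ref{def-toric}. In the finitely generated case this answers a question of Ross and Zelditch, who asked for a reasonable map from $X$ to $\Delta$. Harada and Kaveh expected a similar statement to hold without finite generation.

The main results of Part~\ref{part-1} make no assumption on the semigroup.

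\begin{Th*}[A]
Let $(X,\omega)$ and $\Delta$ be as in (I) or (II).
\begin{itemize}
\item[(1)] Every convex body $K\subset\Delta^\circ$ is the image of a toric system on $(X,\omega)$.
\item[(2)] There is an integrable system $\mu:X\to\R^n$, in the sense of \cite{HK}, with image exactly $\Delta$. The open set $\mu^{-1}(\Delta^\circ)$ is dense, and on it $\mu$ generates a Hamiltonian $T^n$-action all of whose stabilizers equal the $2$-torsion subgroup of $T^n$.
\end{itemize}
\end{Th*}

\begin{Th*}[B]
In settings (I) and (II) there is a symplectic embedding $\Delta^\circ\times T^n\to X$ whose image is dense and has full measure.
\end{Th*}

Part (2) of Theorem A is the statement of \cite[Theorem B]{HK} with the hypothesis of finite generation deleted. It follows from (1) by rescaling, and the price is that the action has a kernel. Theorem B has a free action and the whole of $\Delta^\circ$, but says nothing about continuity. One would like to have everything at once, that is, a toric system with image $\Delta$. The main result of Part~\ref{part-2} is that this is impossible in general.

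\begin{Th*}[C]
Let $X$ be a del Pezzo surface of degree four, presented as a blow-up of $\PP^2$, and let $L=5H-E_1-\dots-E_5$, which is very ample. There is a valuation with one-dimensional leaves, with values in lexicographically ordered $\Z^2$, whose Newton--Okounkov body $\Delta$ is equivalent under $\mathrm{GL}_2(\Z)\ltimes\Z^2$ to the pentagon
\[
\Pi=\conv\{(5,0),\ (0,5),\ (0,\tfrac32),\ (1,1),\ (\tfrac72,0)\}.
\]
For no K\"ahler form in $c_1(L)$ is $\Delta$ the image of a toric system. The same failure occurs for a very ample line bundle on a smooth rational surface, with the valuation given by a flag of smooth subvarieties of that surface.
\end{Th*}

We note that:
\begin{itemize}
\item[(i)] Consider the three properties ``continuous on $X$'', ``image all of $\Delta$'' and ``free action''. By Theorems A and B any two of them can always be achieved. By Theorem C the three together cannot.
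\item[(ii)] Theorem C does not refer to a particular construction. It says that there is no symplectic embedding $\Delta^\circ\times T^2\to X$ whose action variables extend continuously to $X$ (Remark~\ref{rem-equiv}).
\item[(iii)] In Theorem A(1) the hypothesis $K\subset\Delta^\circ$ cannot be weakened to $K\subsetneq\Delta$ (Remark~\ref{rem-proper}).
\end{itemize}

On the other hand, finite generation is not necessary for the three properties to hold together. In Section~\ref{sec-examples} we show that every closed symplectic manifold with rational class carries a toric system whose image is a simplex of full volume. For a very ample line bundle this simplex is the Newton--Okounkov body of a flag of linear sections.

We now describe the closest earlier work. The theorem of \cite{HK} rests on Anderson's toric degenerations \cite{An}. Without finite generation, Kaveh \cite{Ka} found toric open subsets of $X$ of almost full volume. Witt Nystr\"om \cite{WN} realized relatively compact parts of a toric domain over $\Delta$ as K\"ahler submanifolds, after changing the form in its class; see also \cite{CW}. These results use valuations defined by local coordinates or flags, and they do not produce functions on all of $X$. The gluing in Section~\ref{sec-kahler} is Witt Nystr\"om's method, carried out in families, and Theorem B is a limiting form of his theorem and Kaveh's. Transcendental Okounkov bodies were related to toric degenerations in \cite{DRWXZ}. In Part~\ref{part-2}, the minimization over lattice polygons is the one that underlies the ECH capacities of toric domains \cite{Hu,CCFHR}, and our pentagon resembles the polygons studied in \cite{CFKLRS}. We know of no earlier obstruction to the continuity of action variables on an Okounkov body. Section~\ref{sec-examples} adds an observation about continuity to constructions of Biran \cite{Bi} and Opshtein \cite{Op1,Op2}.

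Two questions remain open. We do not characterize the valuations for which a toric system with image $\Delta$ exists. Also, our counterexamples have dimension two, the smallest possible, and we do not construct any in higher dimensions.

We briefly indicate the proofs. For Theorem A we find a chart in which the valuation is monomial and one coordinate hyperplane is not exceptional. Gluing plurisubharmonic functions in this chart embeds $K\times T^n$ in $X$. The non-exceptional hyperplane lets us extend the action variables to a continuous map $X\to K$ with connected fibers. A convergent sequence of Hamiltonian deformations then makes the toric part dense. For Theorem C we study pseudoholomorphic quintics through fifteen points. The pentagon is chosen so that they must spend all their area in the toric part, where they converge to one algebraic curve. If the action variables were continuous, each end of this curve would be capped off separately with zero area. This contradicts the fact that the vertex $(\frac72,0)$ is not integral.

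\part{Integrable systems from arbitrary valuations}\label{part-1}

\section{Preliminaries for Part 1}\label{sec-prelim1}

We normalize $dd^c=\frac{i}{2\pi}\partial\bar\partial$. On $(\C^*)^n$ we use the coordinates $x_i=\log|z_i|^2$ and $\theta_i=\arg z_i/2\pi$. Then $d^cx_i=d\theta_i$, so for a smooth function $g$ of $x$ we have
\begin{equation}\label{eq-ddc}
dd^cg=\sum_i d\Big(\frac{\partial g}{\partial x_i}\Big)\wedge d\theta_i .
\end{equation}
This form is K\"ahler where the Hessian of $g$ is positive definite.

In setting (I), $\Z^n$ carries a total order $\prec$ compatible with addition, and $v$ is trivial on $\C^*$. That $v$ has one-dimensional leaves means that its residue field is $\C$. For a nonzero rational section $e$ of $L$, the body $\Delta$ is the closed convex hull of the points $v(s/e^k)/k$, where $k\geq1$ and $0\neq s\in H^0(X,L^k)$. Changing $e$ translates $\Delta$. If $L$ is very ample, this is the body of the homogeneous coordinate ring used in \cite{HK}, since that ring contains all sections of high degree.

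In setting (II), $\Delta$ is the closure of the set of valuation vectors of closed positive currents with analytic singularities in the class of $\omega$ or of its pullback. Choose coordinates at the point $Y_n$ with $Y_i=\{z_1=\dots=z_i=0\}$. If a current has local potential $c\log\sum_j|f_j|^2+O(1)$ there, its valuation vector is $c$ times the lexicographically smallest exponent occurring in the Taylor series of the $f_j$.

The volume formula for $\Delta$ is proved in \cite{KK,LM} in setting (I) and in \cite[Theorem 1.1]{DRWXZ} in setting (II). Our theorems are unaffected by translating $\Delta$ or by applying an element of $\mathrm{GL}_n(\Z)$, since these maps lift to symplectomorphisms of $\R^n\times T^n$.

By a \emph{K\"ahler potential} we mean a smooth function $u$ on $X$ with $\omega_u:=\omega+dd^cu>0$. We use two facts from pluripotential theory.
\begin{itemize}
\item[(P1)] Every $\omega$-plurisubharmonic ($\omega$-psh) function on $X$ is a decreasing limit of K\"ahler potentials \cite{BK}.
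\item[(P2)] There is a smooth regularized maximum $\rmax(t_1,\dots,t_l)$ with $\max\leq\rmax\leq\max+1$. It equals $t_j$ whenever $t_j$ exceeds the other arguments by at least $1$. It commutes with adding a constant to all arguments, and it takes smooth strictly $\omega$-psh functions to a smooth strictly $\omega$-psh function \cite[I.5.18]{De}.
\end{itemize}

\section{A chart adapted to the valuation}\label{sec-chart}

It is well known that a valuation with one-dimensional leaves becomes monomial on some model (see e.g.\ \cite{KnK}). We need to know in addition that the last coordinate hyperplane can be taken to be non-exceptional.

\begin{Prop}\label{prop-chart}
In settings (I) and (II) there are a compact connected complex manifold $Y$, a bimeromorphic morphism $\pi:Y\to X$, a closed analytic subset $D\subset Y$, and coordinates $z_1,\dots,z_n$ on a neighborhood of a closed unit polydisc $\overline\DD\subset Y$ centered at a point $p$, such that:
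\begin{itemize}
\item[(a)] $\pi$ maps $Y\setminus D$ isomorphically onto $X\setminus\pi(D)$, and $D\cap\overline\DD\subset\{z_1\cdots z_{n-1}=0\}$.
\item[(b)] In setting (I), the $z_i$ are rational functions, the $v(z_i)$ form a basis of $\Z^n$, and in this basis $v(f)$ is the $\prec$-smallest exponent in the Taylor series of $f$, for all $0\neq f\in\mathcal O_{Y,p}$. In setting (II), $Y_i\cap\DD=\{z_1=\dots=z_i=0\}$.
\end{itemize}
\end{Prop}

\begin{proof}
In setting (II), let $Y$ be the manifold carrying the flag, and let $D$ be empty or the exceptional divisor. (If $n=1$, then $Y=X$ and $D=\emptyset$.)

In setting (I), choose rational functions $f_1,\dots,f_n$ whose values generate $\Z^n$. By Hironaka's principalization theorem \cite[Chapter 3]{Ko} there is a sequence of blow-ups $X_k\to\dots\to X_0=X$ with smooth centers, possibly of codimension one, with the following properties. Put $D_0=\emptyset$, and let $D_{j+1}$ be the preimage of the union of $D_j$ and the $j$-th center. Then each $D_j$ is a simple normal crossing divisor, the $j$-th center has simple normal crossings with $D_j$, and the zeros and poles of the $f_l$ on $X_k$ lie in $D_k$.

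Let $p_j$ be the center of $v$ on $X_j$. It is a closed point, because the residue field of $v$ is $\C$. Let $n_j$ be the number of components of $D_j$ through $p_j$, and let $\Lambda_j\subset\Z^n$ be generated by the values of their local equations. Units of $\mathcal O_{X_j,p_j}$ have value $0$. Hence $\Lambda_k=\Z^n$ and $n_k=n$. Since $n_0=0$, there is a largest index $i$ with $n_i<n$.

For $i\leq j<k$ choose regular parameters $z^{(j)}$ at $p_j$ in which the components of $D_j$ through $p_j$, and the $j$-th center if it contains $p_j$, are coordinate subspaces. In the standard charts of a blow-up, every component of $D_{j+1}$ through $p_{j+1}$ has a Laurent monomial in $z^{(j)}$ as a local equation. So $\Lambda_{j+1}$ lies in the group generated by the values of the $z^{(j)}$. For $j>i$ this group is $\Lambda_j$, because $n_j=n$. It follows that $\Lambda_{i+1}=\Z^n$, and so the values of the $z^{(i)}$ form a basis. Take $Y=X_i$, $D=D_i$, $p=p_i$ and $z=z^{(i)}$. As $n_i<n$, statement (a) holds after renumbering and rescaling the coordinates.

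Let $0\neq f\in\mathcal O_{Y,p}$. Let $\alpha_1,\dots,\alpha_r$ be those exponents of its Taylor series which are minimal for the coordinatewise order. Then $f$ lies in the ideal generated by the $z^{\alpha_l}$ in the completed local ring, hence also in $\mathcal O_{Y,p}$. Thus
\begin{equation}\label{eq-units}
f=\sum_{l=1}^r h_l\,z^{\alpha_l}.
\end{equation}
Comparing the coefficients of $z^{\alpha_l}$ shows that each $h_l$ is a unit. The terms of \eqref{eq-units} therefore have the distinct values $\alpha_l$, and (b) follows.
\end{proof}

We fix such a chart, and in setting (II) we let $\prec$ be the lexicographic order. In both settings the standard basis vectors $e_i$ satisfy $e_i\succ0$. Shrinking the chart, we may assume that $\omega=dd^c\psi$ near $\pi(\overline\DD)$, with $\psi$ smooth. By means of $\pi$ and the coordinates $(x,\theta)$ we regard $\R^n_{<0}\times T^n$ as an open subset of $X$.

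\begin{Def}
A \emph{sector} is a set $\{x\in\R^n: m\cdot x<-R\text{ for all }m\in E\}$, where $R>0$ and $E\subset\Z^n$ is a finite set of elements $\succ0$ containing $e_1,\dots,e_n$. A vector $\alpha\in\R^n$ is a \emph{slope} if there are an $\omega$-psh function $\varphi$ on $X$ and a sector $C$ such that $\varphi-\alpha\cdot x$ is bounded on $C\times T^n$.
\end{Def}

The convex hull of $E$ does not contain $0$, since otherwise a nonempty sum of elements $\succ0$ would vanish. So sectors are nonempty open convex sets. The intersection of two sectors contains a sector. For every sector $C_0$ and every ball $B$ there is a sector $C$ with $C+B\subset C_0$.

\begin{Lem}\label{lem-slopes}
After a translation of $\Delta$, every compact subset of $\Delta^\circ$ lies in the interior of the convex hull of finitely many slopes.
\end{Lem}

\begin{proof}
It suffices to show that $\Delta$ is the closed convex hull of a set of slopes. Formula \eqref{eq-units} also holds for a holomorphic germ $f\neq0$ at $p$. If $\alpha_1$ is the $\prec$-smallest exponent, it shows that $\log|f|^2-\alpha_1\cdot x$ is bounded on a sector: include the $\alpha_l-\alpha_1$, $l>1$, in $E$ and take $R$ large. In the same way $\log\sum_j|f_j|^2-\alpha\cdot x$ is bounded on a sector, where $\alpha$ is the smallest exponent occurring in any $f_j$.

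In setting (I), take $e$ to be a local frame at $\pi(p)$, and give $L$ a metric with curvature $\omega$. The $\omega$-psh function $\frac1k\log\|s\|^2$ then shows that $v(s/e^k)/k$ is a slope. In setting (II), every $\pi^*\omega$-psh function on $Y$ is the pullback of an $\omega$-psh function on $X$. So the valuation vectors of Section~\ref{sec-prelim1} are slopes.
\end{proof}

\section{Toric K\"ahler forms on the chart}\label{sec-kahler}

Let $K$ be a convex body and $w\in\R^n$, with $w+K\subset\R^n_{<0}$. We call a K\"ahler potential $u$ \emph{$(K,w)$-standard} if $u+\psi-\frac12|x-w|^2$ is constant on $(w+K)\times T^n$. Such potentials form a convex set. For each of them, \eqref{eq-ddc} shows that
\[
\iota_w:K\times T^n\to(X,\omega_u),\qquad \iota_w(y,\theta)=(w+y,\theta),
\]
is a symplectic embedding. The next proposition adapts the construction of \cite{WN}.

\begin{Prop}\label{prop-standard}
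Let $K\subset\Delta^\circ$ be a convex body. There is a sector $C$ such that, for every compact segment $I\subset C$, there is a smooth family $(u_w)_{w\in I}$ in which $u_w$ is a $(K,w)$-standard potential.
\end{Prop}

\begin{proof}
Choose a convex body $K'\subset\Delta^\circ$ containing $K$ in its interior. By Lemma~\ref{lem-slopes} there are slopes $\alpha_1,\dots,\alpha_l$ whose convex hull contains $K'$ in its interior. Put $h(\xi)=\max_j\alpha_j\cdot\xi$. There are $\omega$-psh functions $\varphi_j$, a sector $C_0$ and a constant $c$ such that $|\varphi_j+\psi-\alpha_j\cdot x|\leq c$ on $C_0\times T^n$ for all $j$.

We first construct a radius $\rho$, with $K$ inside the open ball $B_\rho$, and a smooth function $g$ on $\R^n$ with positive definite Hessian, such that $g-\frac12|\xi|^2$ is constant on $K$ and
\begin{equation}\label{eq-g}
g>h+c+3\ \text{ on }K,\qquad g<h-c-3\ \text{ on }\partial B_\rho .
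\end{equation}
The function $g_0(\xi)=\max_{y\in K'}(y\cdot\xi-\frac12|y|^2)$ is convex and Lipschitz. It equals $\frac12|\xi|^2$ on $K'$, and $h-g_0\to\infty$ at infinity. Convolve $g_0$ with a radial mollifier of small support; on $K$ this only adds a constant. Add a further constant to obtain the first inequality in \eqref{eq-g}, and then choose $\rho$ so that the second holds. Finally replace the resulting function $g_1$ by $(1-\epsilon)g_1+\frac\epsilon2|\xi|^2$ with $\epsilon>0$ small.

Choose a sector $C$ with $C+\overline B_\rho\subset C_0$, and let $I\subset C$ be given. By (P1) there are K\"ahler potentials $\tilde\varphi_j$ with
\[
|\tilde\varphi_j+\psi-\alpha_j\cdot x|\leq c+1\quad\text{on }(I+\overline B_\rho)\times T^n .
\]
Indeed, the lower bound holds for every term of a sequence decreasing to $\varphi_j$. The subsets of $(I+\overline B_\rho)\times T^n$ on which the terms satisfy $\tilde\varphi_j+\psi-\alpha_j\cdot x\geq c+1$ are compact and decrease to the empty set, so they are eventually empty.

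For $w\in I$ put $\Phi_w=\rmax(\tilde\varphi_1-\alpha_1\cdot w,\dots,\tilde\varphi_l-\alpha_l\cdot w)$. This is a K\"ahler potential, and $|\Phi_w+\psi-h(x-w)|\leq c+2$ on $(w+\overline B_\rho)\times T^n$. Define
\[
u_w=\begin{cases}\rmax\big(\Phi_w,\ g(x-w)-\psi\big)&\text{on }(w+B_\rho)\times T^n,\\ \Phi_w&\text{elsewhere.}\end{cases}
\]
By \eqref{eq-g} and (P2), the first expression equals $\Phi_w$ near $(w+\partial B_\rho)\times T^n$, and equals $g(x-w)-\psi$ on $(w+K)\times T^n$. So $u_w$ is a $(K,w)$-standard potential, and it depends smoothly on $w$.
\end{proof}

\begin{Lem}\label{lem-moser}
A smooth path $(u_t)_{t\in[0,1]}$ of K\"ahler potentials determines a symplectomorphism $f:(X,\omega_{u_0})\to(X,\omega_{u_1})$. If $u_t$ is $(K,w_t)$-standard for a smooth path $w_t$, then $f\circ\iota_{w_0}=\iota_{w_1}$ on $K\times T^n$.
\end{Lem}

\begin{proof}
Let $f$ be the time-one flow of Moser's vector field $V_t$, defined by $\omega_{u_t}(V_t,\cdot)=-d^c\dot u_t$. On $(w_t+K^\circ)\times T^n$ the function $\dot u_t+\dot w_t\cdot x$ is constant. Hence $-d^c\dot u_t=\dot w_t\cdot d\theta$ there, which means that $V_t=\dot w_t\cdot\partial_x$.
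\end{proof}

\begin{proof}[Proof of Theorem B]
Exhaust $\Delta^\circ$ by convex bodies $K_1\subset K_2^\circ\subset K_2\subset\cdots$. Let $C_j$ be a sector given by Proposition~\ref{prop-standard} for $K_j$. We may assume that $C_{j+1}\subset C_j$. Choose $w_j\in C_j$ and a $(K_j,w_j)$-standard potential $u_j$.

The segment $[w_j,w_{j+1}]$ lies in $C_j$, so it carries a smooth family of $(K_j,w)$-standard potentials. Join $u_j$ linearly to the initial member of this family, and join its final member linearly to $u_{j+1}$, which is $(K_j,w_{j+1})$-standard. Applying Lemma~\ref{lem-moser} to these three paths gives a symplectomorphism $f_j:(X,\omega_{u_j})\to(X,\omega_{u_{j+1}})$ with $f_j\circ\iota_{w_j}=\iota_{w_{j+1}}$ on $K_j\times T^n$. Let $f_0:(X,\omega)\to(X,\omega_{u_1})$ be any symplectomorphism.

The embeddings $(f_{j-1}\circ\dots\circ f_0)^{-1}\circ\iota_{w_j}$ of $K_j\times T^n$ extend one another. They define an injective symplectic map $\Delta^\circ\times T^n\to X$. Its image is open and has volume $\vol\Delta=\int_X\omega^n/n!$, so it has full measure and is dense.
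\end{proof}

\section{Construction of the integrable system}\label{sec-construction}

We first extend the action variables continuously, ignoring density. We repeatedly use the following fact: under a continuous surjection of compact Hausdorff spaces with connected fibers, the preimage of a connected set is connected.

\begin{Prop}\label{prop-monotone}
Let $K$ be a convex body with $w+K\subset\R^n_{<0}$. There is a continuous surjection $\mu_0:X\to K$ with connected fibers such that $\mu_0\circ\iota_w(y,\theta)=y$ and $\mu_0^{-1}(K^\circ)=\iota_w(K^\circ\times T^n)$.
\end{Prop}

\begin{proof}
By Proposition~\ref{prop-chart}(a), $\pi$ identifies $\Omega=\{z\in\DD: z_1\cdots z_{n-1}\neq0\}$ with an open subset of $X$, and $X\setminus\Omega=\pi(Y\setminus\Omega)$. The set $Y\setminus\DD$ is connected, because $Y$ and $\partial\DD$ are. The set $Y\setminus\Omega$ is its union with the connected sets $\overline\DD\cap\{z_i=0\}$, $i<n$, each of which meets it. Hence $X\setminus\Omega$ is connected.

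The map $(|z_1|,\dots,|z_n|):\Omega\to(0,1)^{n-1}\times[0,1)$ is a proper surjection with connected fibers. Compose it with a suitable increasing homeomorphism in each coordinate. We obtain a proper surjection $\sigma$ of $\Omega$ onto a closed half-space $H=\R^{n-1}\times[-c,\infty)$, such that $K\subset H^\circ$, $\sigma^{-1}(K)=(w+K)\times T^n$, and $\sigma=x-w$ on this set. Extend $\sigma$ to a map from $X$ to the one-point compactification $H^+$, by sending $X\setminus\Omega$ to $\infty$. The extension is continuous and has connected fibers.

The pair $(H^+,K)$ is homeomorphic to a pair of concentric closed balls. Indeed, a radial homeomorphism with compact support in $H^\circ$ turns $K$ into a round ball, and a M\"obius transformation then makes this ball concentric with $H^+$. So there is a retraction $r:H^+\to K$ with connected fibers and $r^{-1}(K^\circ)=K^\circ$. Take $\mu_0=r\circ\sigma$.
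\end{proof}

Connectedness of the fibers allows us to bring the toric part close to any given point while changing $\mu_0$ very little. We do this infinitely often, in the manner of approximation by conjugation \cite{AK}.

\begin{Prop}\label{prop-dense}
Let $(M,\omega)$ be a closed connected symplectic manifold. Let $\mu_0:M\to K$ be a continuous map with connected fibers which satisfies condition (a) of Definition~\ref{def-toric}. Then $M$ carries a toric system with image $K$.
\end{Prop}

\begin{proof}
Put $d(y)=\dist(y,\partial K)$, and let $O_1,O_2,\dots$ be a base of nonempty open sets of $M$. Starting from $\epsilon_0=1$, we construct symplectomorphisms $f_j$, maps $\mu_j=\mu_{j-1}\circ f_j$ and numbers $0<\epsilon_j\leq\epsilon_{j-1}/2$ such that:
\begin{itemize}
\item[(i)] $f_j$ is supported in $\mu_{j-1}^{-1}(B_j)$, for an open ball $B_j$ of radius $\epsilon_{j-1}$ centered on $\partial K$;
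\item[(ii)] $O_j$ meets $U_j:=\{d\circ\mu_j>\epsilon_j\}$.
\end{itemize}
Choose $q\in O_j$. If $\mu_{j-1}(q)\in K^\circ$, let $f_j$ be the identity. Otherwise center $B_j$ at $\mu_{j-1}(q)$. The open set $\mu_{j-1}^{-1}(B_j)$ is connected, since $\mu_{j-1}$ has connected fibers and $B_j\cap K$ is convex. It contains a point $q'$ lying over $K^\circ$. The compactly supported Hamiltonian diffeomorphisms of a connected symplectic manifold act transitively on it, so we can choose $f_j$ as in (i) with $f_j(q)=q'$. In both cases $\mu_j(q)\in K^\circ$, and (ii) holds if $\epsilon_j$ is small enough.

By (i) we have $|\mu_j-\mu_{j-1}|\leq2\epsilon_{j-1}$. So $\mu_j$ converges uniformly to a continuous map $\mu:M\to K$. For $i>j$, the support of $f_i$ lies in $\{d\circ\mu_{i-1}<\epsilon_j\}$. By induction on $i$, the map $f_i$ is therefore the identity on $U_j$, and $\{d\circ\mu_i>\epsilon_j\}=U_j$. In the limit, $\mu=\mu_j$ on $U_j$ and $d\circ\mu\leq\epsilon_j$ off $U_j$. Hence $\mu^{-1}(K^\circ)=\bigcup_jU_j$, which is dense by (ii).

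Let $\iota^0$ be the symplectomorphism given by condition (a) for $\mu_0$, and put $\iota^j=(f_1\circ\dots\circ f_j)^{-1}\circ\iota^0$. Then $\iota^j$ maps $\{d>\epsilon_j\}\times T^n$ onto $U_j$. On this set $\mu\circ\iota^j=y$, and $\iota^i=\iota^j$ for all $i>j$. These maps glue to the symplectomorphism required in (a).
\end{proof}

\begin{proof}[Proof of Theorem A]
By Proposition~\ref{prop-standard} there is a $(K,w)$-standard potential $u$ for some $w$. Propositions~\ref{prop-monotone} and~\ref{prop-dense} give a toric system with image $K$ on $(X,\omega_u)$, which is symplectomorphic to $(X,\omega)$. This proves (1).

For (2), choose $a\in\Delta^\circ$, and let $\mu'$ be a toric system with image $\frac12(\Delta+a)\subset\Delta^\circ$. Then $\mu=2\mu'-a$ has image $\Delta$. On $\mu^{-1}(\Delta^\circ)$ it generates the free action of $\mu'$ composed with the doubling homomorphism of $T^n$.
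\end{proof}

\part{An obstruction to continuity}\label{part-2}

\section{Preliminaries for Part 2}\label{sec-prelim2}

We begin with two reformulations of what Theorem C excludes.

\begin{Rem}\label{rem-equiv}
Suppose that $\vol K=\int_M\omega^n/n!$, as is the case for an Okounkov body.

Let $\iota:K^\circ\times T^n\to M$ be a symplectic embedding such that $y\circ\iota^{-1}$ extends to a continuous map $\mu$ on $M$. The image of $\iota$ has full measure, so it is dense. If $\mu(q)\in K^\circ$, then $q$ is a limit of points in a compact part of the image, so it lies in the image. Thus $\mu$ is a toric system.

Next let $\mu$ be a continuous map of $M$ onto $K$ whose restriction to $\mu^{-1}(K^\circ)$ is the moment map of a free $T^n$-action. This restriction is a proper submersion onto a contractible base. So each component of $\mu^{-1}(K^\circ)$ has global action-angle coordinates \cite{Du}, and the previous case applies.
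\end{Rem}

For an $\omega$-compatible almost complex structure $J$, a \emph{closed $J$-curve} is a finite collection of nonconstant $J$-holomorphic maps from closed connected Riemann surfaces. We identify it with its image, counted with multiplicities. Area always means the integral of the symplectic form. We use the following known results.

\begin{itemize}
\item[(H1)] \emph{Existence.} Let $X$ be a blow-up of $\PP^2$ with a K\"ahler form $\omega$. Let $A$ be a nef class with $A^2>0$ and $k=\frac12(A^2+c_1(A))\geq0$. Then for every compatible $J$, and any $k$ points, there is a closed $J$-curve of class $A$ through these points.

Indeed, Taubes' invariant $\mathrm{Gr}(A)$ is nonzero by wall crossing. Exceptional classes are effective, so $A$ is nonnegative on them. Hence $\mathrm{Gr}(A)$ counts embedded curves of fixed genus through $k$ generic points for generic $J$; see \cite{Ta} and \cite[\S2.1]{MO}. The general case follows by Gromov compactness.

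\item[(H2)] \emph{Monotonicity.} Let $X'$ be a compact subset of an open set $X''\subset X$, and let $J_*$ be compatible. There is $\epsilon>0$ such that, whenever $J=J_*$ on $X''$, every closed $J$-curve meeting $X'$ has area at least $\epsilon$ in $X''$ \cite{Si}. Likewise, by Lelong's inequality, a closed analytic curve in a ball of radius $\delta$ in projective space which passes through the center has area at least $\epsilon(\delta)>0$.

\item[(H3)] \emph{Bishop's theorems} \cite{Bis,Ch}. An analytic curve of finite area in the complement of an analytic subset of a K\"ahler manifold has analytic closure. A sequence of effective analytic $1$-cycles of bounded area has a subsequence converging, as currents, to an effective analytic $1$-cycle. Points lying on all the cycles lie on the limit.
\end{itemize}

For convex polygons $K$ and $P$, the \emph{mixed area} is
\begin{equation}\label{eq-MV}
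\MV(K,P)=\vol(K+P)-\vol K-\vol P=-\sum_e\min_{y\in K}m_e\cdot y .
\end{equation}
Here $e$ runs over the edges of $P$, and $m_e$ is the inner normal of $e$ having the same length as $e$. A segment is regarded as having two edges. The mixed area is translation invariant, monotone and homogeneous in each argument.

\section{A pentagonal Okounkov body}\label{sec-pentagon}

Let $\Sigma=\conv\{0,e_1,e_2\}$. The pentagon $\Pi$ of Theorem C is obtained from $5\Sigma$ by removing a region of area $\frac52$ at the origin. Put $\Pi_-=\Pi\cap\{y_2\leq\frac{49}{10}\}$.

Fix five distinct points $p_1,\dots,p_5$ on the conic $\zeta_1\zeta_2=1$ in $(\C^*)^2$. Let $Q$ be one of the following Delzant polygons, and let $X$ be the blow-up of the toric surface of $Q$ at $p_1,\dots,p_5$. For an odd integer $N$ such that $NQ$ is a lattice polygon, let $L$ be the line bundle of $NQ$ twisted by $-N(E_1+\dots+E_5)$.
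\begin{itemize}
\item[(1)] $Q=5\Sigma$ and $N=1$. Then $X$ is a del Pezzo surface of degree four, and all such surfaces arise in this way, since the five points lie on a smooth conic. The bundle $L=-K_X+2H$ is very ample.
\item[(2)] $Q$ is obtained from $5\Sigma$ by successively cutting off corners near $(0,5)$, until $(3,7)$ is one of its outer normals. We take the sizes of the cuts in $\Z[\frac13]$, and so small that $Q\supset 5\Sigma\cap\{y_2\leq\frac{49}{10}\}$ and $L$ is ample. We take $N$ to be a power of $3$ so large that $L$ is very ample.
\end{itemize}

Order the monomials $\zeta_1^i\zeta_2^j$ by the weight $3i+7j$, breaking ties by $i$. Let $\lead(f)$ be the largest exponent of a polynomial $f$. Then $-\lead$ extends to a valuation $v$ of $\C(X)$ with one-dimensional leaves. Its order is lexicographic in a suitable basis of $\Z^2$. In case (2) it is, in such a basis, the valuation of the flag formed by the toric curve with outer normal $(3,7)$ and one of the two fixed points on this curve.

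\begin{Prop}\label{prop-body}
Up to translation, the Newton--Okounkov body of $(X,L,v)$ is $-N(\Pi\cap Q)$.
\end{Prop}

\begin{proof}
Let $k$ be a multiple of $N$. A nonzero section of $L^{k/N}$ is a polynomial $f$ with exponents in $kQ$ and multiplicity at least $k$ at each $p_i$. Write $f=(\zeta_1\zeta_2-1)^jh$, where $h$ does not vanish identically on the conic. Then $\lead(f)=(j,j)+\lead(h)$.

Suppose that $j<k$, and let $W$ be the weight of $\lead(h)$. The nonzero Laurent polynomial $h(\tau,\tau^{-1})$ has exponents between $-W/7$ and $W/3$. It has at least $5(k-j)$ zeros in $\C^*$, counted with multiplicity. Hence $W\geq\frac{21}2(k-j)$, that is,
\[
\frac{\lead(h)}{k-j}\in\conv\{(\tfrac72,0),(0,\tfrac32)\}+\R^2_{\geq0}.
\]
Therefore
\[
\frac{\lead(f)}{k}\in\conv\{(\tfrac72,0),(1,1),(0,\tfrac32)\}+\R^2_{\geq0},
\]
and this is also clear if $j\geq k$. The last set meets $5\Sigma$ in $\Pi$. So the Newton--Okounkov body is contained in $-N(\Pi\cap Q)$. Both have area $L^2/2=N^2(\vol Q-\frac52)$, so they are equal.
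\end{proof}

The convex hull of the lattice points of $\Pi$ is
\[
P_0=\conv\{(5,0),\ (0,5),\ (0,2),\ (1,1),\ (4,0)\}.
\]
It contains $16$ lattice points, namely those of $5\Sigma$ other than $(0,0)$, $(1,0)$, $(2,0)$, $(3,0)$ and $(0,1)$. Let $K$ be a polygon with $\Pi_-\subset K\subset\Pi$. The normals $m_e$ of $P_0$, and the faces of $K$ on which they are minimal, are as follows.
\begin{equation}\label{eq-table}
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccc}
m_e&(3,0)&(1,1)&(1,3)&(0,1)&(-5,-5)\\ \hline
\text{face of }K&\{y_1=0\}&(0,\frac32)&(\frac72,0)&\{y_2=0\}&\{y_1+y_2=5\}\\
\min_K m_e\cdot y&0&\frac32&\frac72&0&-25
\end{array}
\end{equation}

\begin{Lem}\label{lem-min}
Let $\Pi_-\subset K\subset\Pi$, and let $P$ be a lattice polygon, possibly a segment, containing at least $16$ lattice points. Then $\MV(K,P)\geq20$, with equality if and only if $P$ is a translate of $P_0$.
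\end{Lem}

\begin{proof}
By \eqref{eq-table}, $\MV(K,P_0)=20$. Suppose first that $K=\Pi$ and $\MV(\Pi,P)\leq20$. Translate $P$ so that it lies in $\R^2_{\geq0}$ and meets both axes. Then $d:=\MV(\Sigma,P)$ is the maximum of $y_1+y_2$ on $P$. As $4\Sigma$ has only $15$ lattice points, $d\geq5$. As $\Pi\supset(0,\frac32)+\frac72\Sigma$, we have $\frac72d\leq20$. So $d=5$ and $P\subset5\Sigma$.

Let $(s,0)$ and $(0,t)$ be the points of $P$ on the two axes that are closest to the origin. The normals $m_e$ lying in $\R^2_{>0}$ add up to $(t,s)$. For these normals the minimum over $5\Sigma$ is $0$. For all other normals, the minima over $\Pi$ and over $5\Sigma$ agree. Hence
\[
\MV(\Pi,P)=25-\sum_{m_e\in\R^2_{>0}}\min_{y\in\Pi}m_e\cdot y\ \geq\ 25-\min(\tfrac72t,\tfrac32s),
\]
where we evaluated at the vertices $(\frac72,0)$ and $(0,\frac32)$. It follows that $t\geq2$ and $s\geq4$. So $P$ omits the same five lattice points of $5\Sigma$ as $P_0$. It must contain the other sixteen, and thus $P=P_0$.

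Since $\MV(\Pi,P)\in\frac12\Z$, we have shown that $\MV(\Pi,P)\geq\frac{41}2$ unless $P$ is a translate of $P_0$. A general $K$ contains the image of $\Pi$ under the homothety with center $(5,0)$ and ratio $\frac{49}{50}$. As $\frac{49}{50}\cdot\frac{41}2>20$, the lemma follows.
\end{proof}

Let $\omega$ be a K\"ahler form in the class $c_1(L)/N$. Its periods lie in $\frac1N\Z$. After rescaling, Proposition~\ref{prop-body} reduces Theorem C to the case $K=\Pi\cap Q$ of the following theorem.

\begin{Th}\label{th-obstruction}
Let $K$ be a rational polygon with $\Pi_-\subset K\subset\Pi$. Then $(X,\omega)$ carries no toric system with image $K$.
\end{Th}

\section{Curves through fifteen points}\label{sec-curves}

In this section and the next we suppose that $\mu:X\to K$ is a toric system as in Theorem~\ref{th-obstruction}, and we put $U=\mu^{-1}(K^\circ)$.

Choose $\ell$ such that $\ell K$ is a lattice polygon. Embed $(\C^*)^2$ in a projective space by the monomials with exponents in $\ell K$. Let $V$ be the closure of the image, with $1/\ell$ times the Fubini--Study form. Its moment map is
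\[
\nu:V\to K,\qquad \nu(\zeta)=\frac1\ell\,\frac{\sum_\alpha|\zeta^\alpha|^2\alpha}{\sum_\alpha|\zeta^\alpha|^2}.
\]
By \eqref{eq-ddc}, $(\nu,\theta)$ is a symplectomorphism from $(\C^*)^2=\nu^{-1}(K^\circ)$ to $K^\circ\times T^2$. We use it to identify $U$ with $(\C^*)^2$. Thus $X$ and $V$ are two compactifications of $U$, and $\mu=\nu$ on $U$. Let $J_T$ be the complex structure of $(\C^*)^2$; it is compatible with $\omega$ on $U$. By Bernstein's theorem \cite{Be}, the divisor of a Laurent polynomial with Newton polygon $P$ has area $\MV(K,P)$.

Choose points $q_1,\dots,q_{15}\in U$ such that no nonzero Laurent polynomial with at most $15$ terms vanishes at all of them. This amounts to the nonvanishing of countably many determinants, none of which is identically zero. Up to a scalar, there is then exactly one nonzero polynomial with exponents in $P_0$ that vanishes at the $q_i$. Its Newton polygon is $P_0$. Let $\Gamma\subset U$ be its divisor, which has area $20$.

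\begin{Lem}\label{lem-rigid}
$\Gamma$ is the only effective analytic $1$-cycle in $U$ which passes through all the $q_i$ and has area at most $20$.
\end{Lem}

\begin{proof}
By (H3) and Chow's theorem, such a cycle is the divisor of a Laurent polynomial. This polynomial has at least $16$ terms, so by Lemma~\ref{lem-min} its Newton polygon is a translate of $P_0$. Hence the cycle is $\Gamma$.
\end{proof}

In particular $\Gamma$ is reduced, since its support also satisfies the hypotheses of the lemma.

Let $A=5H-E_1-\dots-E_5\in H_2(X;\Z)$. In case (2) this class is pulled back from the del Pezzo surface. It is nef, and
\[
A^2=20,\qquad c_1(A)=10,\qquad \omega(A)=20 .
\]
For a compact set $F\subset K^\circ$, an \emph{$F$-curve} is a closed $J$-curve of class $A$ through $q_1,\dots,q_{15}$, for some compatible $J$ on $X$ which equals $J_T$ on $\mu^{-1}(F)$. By (H1) there is an $F$-curve for every such $J$.

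\begin{Lem}\label{lem-converge}
Let $F_1\subset F_2\subset\cdots$ be compact subsets of $K^\circ$ whose interiors cover $K^\circ$, and let $C_j$ be an $F_j$-curve. Then $C_j\to\Gamma$ as currents on $U$. Moreover, the area of $C_j$ outside any neighborhood of $\Gamma$ in $U$ tends to zero.
\end{Lem}

\begin{proof}
By (H3) and a diagonal argument, every subsequence has a further subsequence converging on $U$ to an effective analytic cycle through the $q_i$, of area at most $20$. This cycle is $\Gamma$ by Lemma~\ref{lem-rigid}. The last assertion holds because $C_j$ and $\Gamma$ both have area $20$, and $\omega$ is nonnegative on $C_j$.
\end{proof}

So far we have not used that $\mu$ is continuous outside $U$. Parts of $C_j$ with very small area could still run a long way near $X\setminus U$. We now show that continuity allows us to prevent this. Let $G=\nu(\overline\Gamma)$, where the closure is taken in $V$, and put
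\[
G_s=\{y\in K:\dist(y,G)<s\}.
\]

\begin{Prop}\label{prop-confine}
For every $r>0$ and every compact $F\subset K^\circ$ there is an $F$-curve contained in $\mu^{-1}(G_{3r})$.
\end{Prop}

\begin{proof}
Let $S\subset V$ be the compact set on which $\dist(\nu,G)=r$. Let $W$ be its open $\delta$-neighborhood in $V$, with $\delta$ so small that $0<\dist(\nu,G)<2r$ on $\overline W$. By (H2) there is $\epsilon>0$ such that every closed analytic curve in $W$ which meets $S$ has area greater than $\epsilon$. Since $\overline W$ is disjoint from $\Gamma$, Lemma~\ref{lem-converge} allows us to enlarge $F$ so that
\begin{equation}\label{eq-small}
\text{every $F$-curve has area at most $\epsilon$ in $W\cap U$.}
\end{equation}

Fix a compatible structure $J_*$ on $X$ which equals $J_T$ on $\mu^{-1}(F)$. Choose smooth functions $\kappa_j$ with values in $[0,1]$ and compact support in $G_{2r}\cap K^\circ$, such that each compact subset of $G_{2r}\cap K^\circ$ lies in $\{\kappa_j=1\}$ for large $j$. Let $g_*$ and $g_T$ be the metrics of $J_*$ and $J_T$. Let $J_j$ be the compatible structure obtained by polar decomposition from $(1-\kappa_j\circ\mu)g_*+(\kappa_j\circ\mu)g_T$. Then:
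\begin{itemize}
\item $J_j=J_T$ over $F$ and over $\{\kappa_j=1\}$;
\item $J_j=J_*$ outside $\mu^{-1}(G_{2r})$.
\end{itemize}
Let $C_j$ be a closed $J_j$-curve of class $A$ through the $q_i$. It is an $F$-curve.

By (H3) we may assume that $C_j$ converges on $U\cap\mu^{-1}(G_{2r})$ to an effective analytic cycle $Z$. This cycle passes through the $q_i$ and has area at most $20$. By \eqref{eq-small}, it has area at most $\epsilon$ in $W\cap U$. By (H3) again, the closure of $Z$ in the open subset $\nu^{-1}(G_{2r})$ of $V$ is analytic. By the choice of $\epsilon$, this closure does not meet $S$. Consequently $Z\cap\mu^{-1}(G_r)$ is closed in $U$, and Lemma~\ref{lem-rigid} shows that it equals $\Gamma$. Since $\Gamma$ has area $20$, the area of $C_j$ outside $\mu^{-1}(G_r)$ tends to zero.

Finally consider the subsets $X'=\{\dist(\mu,G)\geq3r\}$ and $X''=\{\dist(\mu,G)>2r\}$ of $X$. Because $\mu$ is continuous, $X'$ is compact and $X''$ is open. On $X''$ every $J_j$ equals $J_*$. By (H2), the curve $C_j$ misses $X'$ when $j$ is large.
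\end{proof}

\section{Failure of continuity}\label{sec-failure}

We first describe the ends of $\Gamma$. Its normalization is a compact Riemann surface with finitely many punctures. To a puncture we attach the nonzero vector $m=(\ord\zeta_1,\ord\zeta_2)\in\Z^2=H_1(U;\Z)$, which is the class of a small positively oriented loop around it. By the Newton--Puiseux theorem, $m$ is a positive multiple of one of the normals $m_e$ of $P_0$, and the vectors belonging to a given edge $e$ add up to $m_e$.

The formula for $\nu$ shows that, at the puncture, $\nu$ tends to a point in the relative interior of the face of $K$ on which $m\cdot y$ is minimal. So $B:=G\cap\partial K$ is finite. For $\beta\in B$, let $m_\beta$ be the sum of the vectors of those punctures at which $\nu$ tends to $\beta$. By \eqref{eq-table}:
\begin{itemize}
\item[(a)] the point $\beta=(\frac72,0)$ lies in $B$, with $m_\beta=(1,3)$;
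\item[(b)] the points $\beta\in B$ interior to the edge $\{y_1=0\}$ satisfy $m_\beta\cdot\beta=0$ and $\sum m_\beta=(3,0)$;
\item[(c)] the points $\beta\in B$ interior to the edge $\{y_2=0\}$ satisfy $m_\beta\cdot\beta=0$ and $\sum m_\beta=(0,1)$.
\end{itemize}

On $U$ we have $\omega=d\lambda$, where $\lambda=y_1d\theta_1+y_2d\theta_2$. As $X$ is simply connected, every $1$-cycle $\gamma$ in $U$ bounds a $2$-chain $c$ in $X$. The formula
\[
\chi([\gamma])=\int_c\omega-\int_\gamma\lambda
\]
defines a homomorphism $\chi:\Z^2\to\R/\frac1N\Z$. Indeed, by Stokes' theorem and the condition on the periods of $\omega$, the right side depends only on $[\gamma]\in H_1(U;\Z)$ modulo $\frac1N\Z$.

\begin{Prop}\label{prop-flux}
For every $\beta\in B$ we have $\chi(m_\beta)=-m_\beta\cdot\beta$ in $\R/\frac1N\Z$.
\end{Prop}

\begin{proof}
Choose a smooth function $\eta:\R^2\to[0,1]$ which equals $1$ near $\beta$ and $0$ near the other points of $B$. The closure of $\{0<\eta<1\}$ meets $G$ in a compact subset of $K^\circ$. Fix $r$ so small that it also meets $\overline{G_{3r}}$ in a compact subset $F_0$ of $K^\circ$. By Proposition~\ref{prop-confine} there is a sequence $C_j$ as in Lemma~\ref{lem-converge} with $C_j\subset\mu^{-1}(G_{3r})$.

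We write $\eta$ also for $\eta\circ\mu$. Let $C$ be $C_j$ or $\Gamma$. The part of $C$ on which $0<\eta<1$ lies in the compact subset $\mu^{-1}(F_0)$ of $U$. For almost every $s\in(0,1)$, the part $c_s$ of the parametrizing surface on which $\eta>s$ has a smooth compact boundary $\gamma_s$ mapping to $U$. By Stokes' theorem, the class $m(C)=[\gamma_s]\in\Z^2$ and the number
\[
I(C)=\int_{c_s}\omega-\int_{\gamma_s}\lambda
\]
do not depend on $s$. Averaging over $s$ with the coarea formula gives
\begin{equation}\label{eq-average}
m(C)=-\int_Cd\eta\wedge d\theta,\qquad I(C)=\int_C\eta\,\omega+\int_Cd\eta\wedge\lambda .
\end{equation}

For $C=C_j$ the surface $c_s$ is compact, so $I(C_j)\equiv\chi(m(C_j))$. For $C=\Gamma$, the surface $c_s$ has punctures, namely those at which $\nu$ tends to $\beta$. The integral of $\lambda$ over a shrinking loop around such a puncture tends to $m\cdot\beta$. So Stokes' theorem gives $m(\Gamma)=m_\beta$ and $I(\Gamma)=-m_\beta\cdot\beta$.

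By Lemma~\ref{lem-converge}, each integral in \eqref{eq-average} for $C_j$ converges to the corresponding integral for $\Gamma$. For the terms containing $d\eta$, this is because the integration takes place in a fixed compact subset of $U$. For the term $\int\eta\,\omega$, it is because no area escapes from $U$. Thus $m(C_j)=m_\beta$ for large $j$, and $\chi(m_\beta)\equiv I(C_j)\to-m_\beta\cdot\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-obstruction}, and of Theorem C]
By Proposition~\ref{prop-flux} and (a)--(c),
\[
\chi(1,3)=-\tfrac72,\qquad\chi(3,0)=0,\qquad\chi(0,1)=0 .
\]
Since $3\,(1,3)=(3,0)+9\,(0,1)$, it follows that $\frac{21}2\in\frac1N\Z$. This is impossible, as $N$ is odd.
\end{proof}

\begin{Rem}\label{rem-proper}
On the del Pezzo surface, Theorem~\ref{th-obstruction} applies to $K=\Pi_-$, which is a proper subset of $\Pi$. So the hypothesis $K\subset\Delta^\circ$ of Theorem A(1) cannot be replaced by $K\subsetneq\Delta$.
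\end{Rem}

\begin{Rem}
The following informal picture, not used above, explains the example. Smooth curves of class $A$ have genus $6$, while $P_0$ has only five interior lattice points. One expects the missing handle to be a cylinder of vanishing area joining the ends of $\Gamma$ at $(\frac72,0)$ and $(0,\frac32)$. The sum $\frac72+\frac32$ is an integer, although neither term is. Continuity of $\mu$ forbids such a cylinder.
\end{Rem}

\section{Examples}\label{sec-examples}

We finish with toric systems of full volume whose construction needs no toric degeneration. The ellipsoid in the next proof is due to Opshtein \cite{Op1,Op2}. We add the observation that its moment map extends continuously.

\begin{Th}\label{th-simplex}
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$ with rational class. Then $M$ carries a toric system whose image is a simplex $\conv\{0,a_1e_1,\dots,a_ne_n\}$, and for which $U$ has full measure.
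\end{Th}

\begin{proof}
We may assume that $[\omega]$ is integral. We prove by induction on $n$ that there is a symplectic embedding of an open ellipsoid $\{\sum_i\pi|z_i|^2/a_i<1\}$ in $M$, with image of full measure, such that $(\pi|z_1|^2,\dots,\pi|z_n|^2)$ extends to a continuous map $\mu$ on $M$. By Remark~\ref{rem-equiv}, $\mu$ is then a toric system.

If $n=1$, the complement of a suitable finite graph in $M$ is an open disc. It is symplectomorphic to the round disc of the same area $a_1$ \cite{GS}. We extend $\pi|z|^2$ by the constant $a_1$.

If $n\geq2$, let $M'\subset M$ be a connected symplectic hypersurface Poincar\'e dual to $k[\omega]$ for some $k\geq1$ \cite{Do}. We use Biran's decomposition \cite{Bi}, in the form \cite[Theorem 1]{Op2}. It states that the complement of a closed null set in $M$ is symplectomorphic to the disc bundle $\{\rho<1/k\}$ in a Hermitian line bundle $\varpi:\mathcal L\to M'$, with the form
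\[
(1-k\rho)\,\varpi^*\omega+d\rho\wedge\alpha .
\]
Here $\rho$ is the squared norm, and $\alpha$ is a connection form with $d\alpha=-k\varpi^*\omega$ and fiber integral $1$.

By induction $M'$ contains an ellipsoid with parameters $(a_2,\dots,a_n)$, coordinates $z'$ and continuous map $\mu'$. Over this ellipsoid we can trivialize $\mathcal L$ so that $\alpha=d\vartheta-k\lambda'$, where $\vartheta\in\R/\Z$ is the fiber angle and $\lambda'$ is the radial primitive of $\omega$. The symplectic form becomes $d(\rho\,d\vartheta+(1-k\rho)\lambda')$. Hence
\[
(z',\rho,\vartheta)\mapsto\big(\sqrt{\rho/\pi}\,e^{2\pi i\vartheta},\ \sqrt{1-k\rho}\;z'\big)
\]
is a symplectomorphism from this part of the disc bundle onto the ellipsoid with parameters $(1/k,a_2,\dots,a_n)$. Its moment map is the restriction of
\[
\mu=\big(\rho,\ (1-k\rho)\,\mu'\circ\varpi\big).
\]
This map is continuous on the whole disc bundle, and tends uniformly to $(1/k,0,\dots,0)$ as $\rho\to1/k$. It therefore extends continuously to $M$.
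\end{proof}

\begin{Ex}
Let $L$ be very ample of degree $d$ on a smooth projective variety $X$. Take a flag $Y_1\supset\dots\supset Y_{n-1}$ of smooth linear sections and any point $p\in Y_{n-1}$. The Newton--Okounkov body of this flag is $\Delta=\conv\{0,e_1,\dots,e_{n-1},de_n\}$; see \cite[\S2]{WN}. In the proof above we may use the $Y_i$ as hypersurfaces, with $k=1$ at each step. This gives a toric system with image $\Delta$.

If the value semigroup is finitely generated, then the vertex $de_n$ is attained by a section of some $L^k$. The restriction of this section to $Y_{n-1}$ vanishes only at $p$, so $L|_{Y_{n-1}}\otimes\mathcal O(-dp)$ is torsion. This fails for very general $p$ whenever $Y_{n-1}$ has positive genus. Thus a toric system with image $\Delta$ can exist without finite generation, although by Theorem C it need not.
\end{Ex}

\begin{thebibliography}{CFKLRS}

\bibitem[An]{An} D. Anderson, \emph{Okounkov bodies and toric degenerations}, Math. Ann. 356 (2013), 1183--1202.

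\bibitem[AK]{AK} D. V. Anosov and A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970), 1--35.

\bibitem[Be]{Be} D. N. Bernstein, \emph{The number of roots of a system of equations}, Funct. Anal. Appl. 9 (1975), 183--185.

\bibitem[Bi]{Bi} P. Biran, \emph{Lagrangian barriers and symplectic embeddings}, Geom. Funct. Anal. 11 (2001), 407--464.

\bibitem[Bis]{Bis} E. Bishop, \emph{Conditions for the analyticity of certain sets}, Michigan Math. J. 11 (1964), 289--304.

\bibitem[BK]{BK} Z. B\l ocki and S. Ko\l odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. 135 (2007), 2089--2093.

\bibitem[CW]{CW} J. Chaidez and B. Wormleighton, \emph{Newton--Okounkov bodies and symplectic embeddings into non-toric rational surfaces}, arXiv:2211.09225.

\bibitem[Ch]{Ch} E. M. Chirka, \emph{Complex analytic sets}, Kluwer, 1989.

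\bibitem[CCFHR]{CCFHR} K. Choi, D. Cristofaro-Gardiner, D. Frenkel, M. Hutchings and V. G. B. Ramos, \emph{Symplectic embeddings into four-dimensional concave toric domains}, J. Topol. 7 (2014), 1054--1076.

\bibitem[CFKLRS]{CFKLRS} C. Ciliberto, M. Farnik, A. K\"uronya, V. Lozovanu, J. Ro\'e and C. Shramov, \emph{Newton--Okounkov bodies sprouting on the valuative tree}, Rend. Circ. Mat. Palermo 66 (2017), 161--194.

\bibitem[DRWXZ]{DRWXZ} T. Darvas, R. Reboulet, D. Witt Nystr\"om, M. Xia and K. Zhang, \emph{Transcendental Okounkov bodies}, arXiv:2309.07584.

\bibitem[De]{De} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem[Do]{Do} S. K. Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. 44 (1996), 666--705.

\bibitem[Du]{Du} J. J. Duistermaat, \emph{On global action-angle coordinates}, Comm. Pure Appl. Math. 33 (1980), 687--706.

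\bibitem[GS]{GS} R. E. Greene and K. Shiohama, \emph{Diffeomorphisms and volume-preserving embeddings of noncompact manifolds}, Trans. Amer. Math. Soc. 255 (1979), 403--414.

\bibitem[HK]{HK} M. Harada and K. Kaveh, \emph{Integrable systems, toric degenerations and Okounkov bodies}, Invent. Math. 202 (2015), 927--985; arXiv:1205.5249.

\bibitem[Hu]{Hu} M. Hutchings, \emph{Quantitative embedded contact homology}, J. Differential Geom. 88 (2011), 231--266.

\bibitem[Ka]{Ka} K. Kaveh, \emph{Toric degenerations and symplectic geometry of smooth projective varieties}, J. Lond. Math. Soc. 99 (2019), 377--402; arXiv:1508.00316.

\bibitem[KK]{KK} K. Kaveh and A. G. Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. 176 (2012), 925--978.

\bibitem[KnK]{KnK} H. Knaf and F.-V. Kuhlmann, \emph{Abhyankar places admit local uniformization in any characteristic}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005), 833--846.

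\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Lectures on resolution of singularities}, Ann. of Math. Stud. 166, Princeton University Press, 2007.

\bibitem[LM]{LM} R. Lazarsfeld and M. Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 783--835.

\bibitem[MO]{MO} D. McDuff and E. Opshtein, \emph{Nongeneric $J$-holomorphic curves and singular inflation}, Algebr. Geom. Topol. 15 (2015), 231--286; arXiv:1309.6425.

\bibitem[Op1]{Op1} E. Opshtein, \emph{Maximal symplectic packings in $\PP^2$}, Compos. Math. 143 (2007), 1558--1575.

\bibitem[Op2]{Op2} E. Opshtein, \emph{Polarizations and symplectic isotopies}, J. Symplectic Geom. 11 (2013), 109--133; arXiv:0911.3601.

\bibitem[Si]{Si} J.-C. Sikorav, \emph{Some properties of holomorphic curves in almost complex manifolds}, in: Holomorphic curves in symplectic geometry, Progr. Math. 117, Birkh\"auser, 1994, 165--189.

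\bibitem[Ta]{Ta} C. H. Taubes, \emph{Seiberg--Witten and Gromov invariants for symplectic $4$-manifolds}, International Press, 2000.

\bibitem[WN]{WN} D. Witt Nystr\"om, \emph{Okounkov bodies and the K\"ahler geometry of projective manifolds}, arXiv:1510.00510.

\end{thebibliography}

\end{document}
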